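# Deterministic subquadratic graph reconstruction from distance queries, and a randomized n^{5/4+o(1)} bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hidden connected bounded-degree graph on $n$ vertices is to be reconstructed from shortest-path distance queries. It was open whether any deterministic algorithm can do this with $o(n^2)$ queries. We give a deterministic polynomial-time algorithm that uses $n^{4/3+o(1)}$ queries. With randomization we use $n^{5/4+o(1)}$ queries, improving the best known bound of $n^{4/3+o(1)}$. We also reconstruct graphs of diameter $D$ deterministically with $Dn^{1+o(1)}$ queries. This is almost linear for every bounded-degree expander.

## 1. Introduction

We are given the vertex set $V$ of a connected, unweighted, undirected graph $G=(V,E)$ with $n$ vertices and maximum degree at most $\Delta$. A query $(u,v)$ returns the distance $d(u,v)$. The task is to find $E$. Without the degree bound, $\Omega(n^2)$ queries are necessary even for trees [RS].

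### Previous results

For constant $\Delta$, the following was known.

**Randomized algorithms.** Mathieu and Zhou [MZ1] (see also Kannan, Mathieu and Zhou [KMZ]) gave an algorithm with $\tilde O(n^{3/2})$ queries. In November 2026, Buraczewski and Gawrychowski [BuG] improved this to $n^{4/3}(\Delta\log n)^{O(\log\log n)}$. The best lower bound is $\Omega(n\log n)$, due to Bastide and Groenland [BaG].

**Deterministic algorithms.** Bastide and Groenland [BaG, Section 5] point out that not even an $o(n^2)$ algorithm is known. Kaudan and Nayyeri [KN1] record as open whether $\tilde O(n^{3/2})$ is achievable. Subquadratic deterministic algorithms were known for special classes, such as graphs of bounded treelength [KN1] or bounded cutwidth [KN2].

**Almost-linear bounds.** These were known for random regular graphs [MZ2] and for several tree-like classes [KMZ, BaG, KN1]. For general graphs they were known for two easier tasks: verifying a given graph, and reconstructing with an oracle that returns entire shortest paths [KMZ].

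### New results

Assume $n\ge 3$ and $\Delta\ge3$, and put
$$\Lambda=\exp\sqrt{\ln n\cdot\ln(\Delta\ln n)}.$$
Thus $\Lambda=n^{o(1)}$ whenever $\Delta=n^{o(1)}$. All constants hidden in $O(\cdot)$ below are absolute.

**Theorem 1.** Every connected $n$-vertex graph of maximum degree at most $\Delta$ can be reconstructed

- **(a)** deterministically, with $n^{4/3}\Lambda^{O(1)}$ distance queries;
- **(b)** by a randomized algorithm that is always correct, with $n^{5/4}\Lambda^{O(1)}$ distance queries in expectation;
- **(c)** deterministically, with $nD\,\Lambda^{O(1)}$ distance queries, where $D$ is the diameter of the graph and need not be known.

The algorithms run in polynomial time (expected polynomial time in (b)).

Part (a) settles both deterministic questions above, and it matches the best previous randomized exponent. Part (b) improves that exponent. Part (c) gives $n^{1+o(1)}$ queries for all graphs of degree and diameter $n^{o(1)}$. Whether $n^{1+o(1)}$ queries suffice for *all* bounded-degree graphs, as asked in [KMZ], remains open.

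### Method and credit

Our neighbor search resembles an idea of Bennett, Black, Nayyeri and Warton [BBNW], who study effective-resistance queries. They find the neighbors of a vertex inside a small set known to contain them, namely a unit resistance ball. This lets them run adjacency-list algorithms through a metric oracle.

We use such a simulation to improve itself. A cover of the edges by small sets gives an expensive neighbor oracle. We run a local search through this oracle to obtain a cover by smaller sets, which gives a cheaper oracle, and we repeat. The algorithm of [BuG] also finds neighbors from a cover of small overlap. Recursion with centers outside the current set appears in the verification algorithm of [KMZ].

There are two main new ingredients.

1. Our local search is deterministic, and its length is bounded by the *diameter* of the set being split. This proves (c) (Section 2).
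2. We reduce general graphs to covers of small diameter, using a deterministic near-linear algorithm for learning a breadth-first search (BFS) tree. This proves (a) and (b) (Sections 3–5).

We also use several standard tools: iterative reweighting in the style of Welzl [W], ball growing as in Awerbuch and Peleg [AP], and the centers of Thorup and Zwick [TZ] as adapted to distance queries in [MZ1, KMZ]. The use of radius-two neighborhoods to control enlarged cells comes from [MZ1]. We prove everything we need.

### Notation

Let $B(x,r)=\{v\in V:d(x,v)\le r\}$ and $\kappa=\Delta^2+1$. Then $|B(x,2)|\le\kappa$ and $\Delta+1\le\kappa$.

If $\Delta\ln n>n$, then $\Lambda\ge n$, and querying all pairs proves the theorem. We therefore assume $\Delta\ln n\le n$, which gives $\Delta\ln n\le\Lambda$. Fixed powers of $\Delta$ and $\log n$ are then absorbed in $\Lambda^{O(1)}$.

A **cover** is a family of subsets of $V$, called *cells*, such that every edge of $G$ has both ends in some cell. It has **overlap** at most $q$ if each vertex lies in at most $q$ cells.

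A set has **diameter** at most $D$ if any two of its vertices are at distance at most $D$ in $G$. It need not induce a connected subgraph. A cover has diameter at most $D$ if all its cells do.

## 2. Reconstruction from a cover of small diameter

**Proposition 2.** Let $D\ge1$ be an integer. Given a cover of overlap at most $q$ and diameter at most $D$, we can reconstruct $G$ deterministically with $nDq^2\Lambda^{O(1)}$ queries.

For the next two lemmas, fix a known cover $\mathcal U$ of overlap at most $q$ whose cells have size at most $K$.

For any $x\in V$, we can find all neighbors of $x$ by querying $x$ against every cell that contains it. This costs at most $qK$ queries. Hence
$$B(x,2)\text{ can be found with at most }(\Delta+1)qK\text{ queries.}\tag{1}$$

### 2.1 Finding a heavy set with a light neighborhood

**Lemma 3.** Let $R\subseteq V$ have size at most $K$ and diameter at most $D$. Let $\omega$ be a positive weight function on $R$, and let $0<\theta\le\omega(R)$. With at most $2\kappa qKD$ queries, we can deterministically find sets $X\subseteq Y\subseteq R$ such that

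1. $\omega(X)\ge\theta$;
2. every vertex of $R$ with a neighbor in $X$ lies in $Y$;
3. $\omega(Y)\le\kappa\,\omega(X)$;
4. $\omega(Y)\le\kappa\theta$ or $|Y|\le\kappa$.

*Proof.* Suppose first that a heaviest vertex $x\in R$ has weight at least $\theta$. Take $X=\{x\}$ and $Y=B(x,1)\cap R$. This costs at most $K$ queries. Since $|Y|\le\kappa$ and $x$ is heaviest, all four properties hold.

Now suppose that every vertex has weight less than $\theta$. Extend $\omega$ by zero outside $R$. For $x\in V$ and an integer $r\ge0$, call $(x,r)$ *heavy* if $\omega(B(x,r))\ge\theta$. No pair $(x,0)$ is heavy, and $(x,D)$ is heavy for every $x\in R$.

Start from $(x,D)$ with any $x\in R$, and repeat the following step.

> At the heavy pair $(x,r)$, find $B(x,2)$ using (1), and query each $y\in B(x,2)$ against all of $R$. If $(y,r-1)$ is heavy for some such $y$, move to that pair. Otherwise stop.

The center may leave $R$. This causes no difficulty, because (1) holds at every vertex of $G$. The radius decreases with each move and remains at least $1$, so the step is executed at most $D$ times. Each execution costs at most $(\Delta+1)qK+\kappa K\le2\kappa qK$ queries.

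Let $(x,r)$ be the final pair, and put
$$X=B(x,r)\cap R,\qquad Y=B(x,r+1)\cap R.$$
Both sets are known, since $x$ was queried against $R$. Properties 1 and 2 are immediate.

Because $r\ge1$, we have
$$B(x,r+1)\subseteq\bigcup_{y\in B(x,2)}B(y,r-1).$$
Indeed, for $v\in B(x,2)$ take $y=v$. For any other $v\in B(x,r+1)$, take the vertex $y$ at distance two from $x$ on a shortest $x$–$v$ path.

By the stopping rule, each of the at most $\kappa$ balls on the right has weight less than $\theta$. Thus $\omega(Y)\le\kappa\theta\le\kappa\,\omega(X)$, which gives properties 3 and 4. ∎

### 2.2 Splitting a cell

Put $b=3\kappa\ln n$.

**Lemma 4.** Let $U\in\mathcal U$ have diameter at most $D$, and let $t\ge1$. With at most $2btqKD$ queries, we can deterministically find a family of subsets of $U$ such that

1. every edge with both ends in $U$ has both ends in some member;
2. every member has size at most $\max\{\kappa,\kappa K/t\}$;
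3. every vertex lies in at most $b$ members.

*Proof.* Start with $R=U$ and all weights equal to $1$. While $R\neq\emptyset$, perform the following round.

> Apply Lemma 3 with $\theta=\omega(R)/t$. Output $Y$, delete $X$ from $R$, and multiply the weight of each vertex of $Y\setminus X$ by $1+\frac1{2\kappa}$.

In one round, the total weight of $R$ changes by at most
$$-\omega(X)+\frac{\omega(Y)}{2\kappa}\;\le\;-\frac{\omega(X)}2\;\le\;-\frac{\omega(R)}{2t}.$$
In particular, $\omega(R)\le|U|\le n$ at all times. All individual weights are at least $1$. So if round $j$ takes place, then $1\le ne^{-(j-1)/(2t)}$. There are therefore at most $1+2t\ln n\le3t\ln n$ rounds. Multiplying by the cost in Lemma 3 gives the query bound.

For property 1, consider the first round in which an end of the edge is deleted. Both ends are in $R$ when that round begins, so both lie in its set $Y$.

For property 2, either $|Y|\le\kappa$, or $|Y|\le\omega(Y)\le\kappa\,\omega(R)/t\le\kappa K/t$.

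For property 3, whenever a vertex lies in $Y$, it is either deleted or reweighted. Its weight never exceeds $n$, and $\ln(1+\frac1{2\kappa})\ge\frac1{2\kappa+1}$. So it is reweighted at most $(2\kappa+1)\ln n$ times. It therefore lies in at most $1+(2\kappa+1)\ln n\le b$ members. ∎

### 2.3 Proof of Proposition 2

Let $s=\lceil\Lambda\rceil$, $K_i=n/s^i$ and $q_i=qb^i$. We construct covers $\mathcal U_0,\mathcal U_1,\dots$, where $\mathcal U_i$ has diameter at most $D$, overlap at most $q_i$, and cells of size at most $K_i$. The given cover is $\mathcal U_0$.

If $K_{i+1}\ge\kappa$, we obtain $\mathcal U_{i+1}$ as follows. Keep each cell of size at most $K_{i+1}$. Replace each larger cell by the family from Lemma 4 with $t=\kappa s$. Throughout this phase, all neighbor searches use the old cover $\mathcal U_i$.

By Lemma 4, the result is a cover with the required overlap and cell sizes. Its diameter is at most $D$, because new cells are subsets of old ones.

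The sizes of the cells of $\mathcal U_i$ sum to at most $q_in$. So at most $q_in/K_{i+1}$ cells are split, and the phase costs at most
$$\frac{q_in}{K_{i+1}}\cdot2b\kappa s\,q_iK_iD=2b\kappa s^2q_i^2\,nD$$
queries.

We stop at the first $k$ with $K_{k+1}<\kappa$. Then $k\le\ln n/\ln s$ and $K_k<\kappa s$. We now find the neighbors of every vertex directly from $\mathcal U_k$, using at most $nq_k\kappa s$ queries. This determines $G$.

Finally, $\ln b=O(\ln(\Delta\ln n))$, so
$$k\ln b=O\!\left(\frac{\ln n\cdot\ln(\Delta\ln n)}{\ln\Lambda}\right)=O(\ln\Lambda).$$
Thus $q_k\le q\Lambda^{O(1)}$. The quantities $k,b,\kappa,s$ are also at most $\Lambda^{O(1)}$. The total number of queries is $nDq^2\Lambda^{O(1)}$. ∎

**Proof of Theorem 1(c).** Query one vertex against all others, and let $D'$ be twice the largest answer. Then $D\le D'\le2D$. Apply Proposition 2 to the cover $\{V\}$ with diameter bound $D'$. ∎

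## 3. Learning a BFS tree deterministically

A **region** is a pair $(a,W)$ with $a\in W\subseteq V$ such that every shortest path from $a$ to a vertex of $W$ lies in $W$. For example, $(a,V)$ is a region.

We call $a$ the *root* and $d(a,v)$ the *depth* of $v$. A *layer* consists of the vertices of $W$ of a given depth, and the *height* is the largest depth in $W$. If $x,y\in W$ are adjacent and $d(a,y)=d(a,x)+1$, then $x$ is a *parent* of $y$ and $y$ is a *child* of $x$. Every non-root vertex has a parent. Choosing one parent for each gives a BFS tree of the region.

**Lemma 5.** Given a region $(a,W)$, we can deterministically find a BFS tree of it with $O(\Delta^2|W|\log^2n)$ queries.

*Proof.* First query $a$ against $W$ to learn all depths. The *cone* of $c\in W$ is
$$W[c]=\{v\in W:d(a,c)+d(c,v)=d(a,v)\}.$$
One query decides whether $v\in W[c]$.

**Cuts.** For $c\ne a$, both $(c,W[c])$ and $(a,W\setminus W[c])$ are regions.

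For the first, a shortest path from $c$ to $v\in W[c]$ extends to a shortest $a$–$v$ path through $c$. Its vertices therefore lie in $W$, and indeed in $W[c]$.

For the second, suppose that a shortest path from $a$ to $v\in W$ contains some $z\in W[c]$. Then
$$d(a,v)=d(a,c)+d(c,z)+d(z,v)\ge d(a,c)+d(c,v),$$
so $v\in W[c]$.

To *cut at $c$* means to query $c$ against $W$, record a parent of $c$, and replace the region by these two regions. This costs at most $|W|$ queries. Depths in $W[c]$ all decrease by $d(a,c)$. Hence they remain known, and a parent in a new region is also a parent in the old one. It thus suffices to keep cutting until all regions are singletons.

**Reducing the height.** We show that a region $(a,W)$ of height $h\ge1$ can be cut into regions of height at most $2h/3$ with $O(\Delta^2|W|\log n)$ queries.

There are at least $h/3$ integers $j$ with $\lceil h/3\rceil\le j\le\lceil2h/3\rceil$. Choose one whose layer $S$ satisfies
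$$|S|\le3|W|/h.\tag{2}$$
We will cut until every vertex of $S$ is a root.

This suffices. Measure depths from $a$. A resulting region whose root has depth at least $j$ has height at most $h-j\le2h/3$. A resulting region whose root has depth less than $j$ contains no vertex of $S$. As it is closed under shortest paths from its root, it contains no vertex of depth $j$ or more. Its height is then at most $j-1\le2h/3$.

We proceed in rounds. In each round, we make one cut in every current region $(a',W')$ for which $S'=S\cap W'$ contains a non-root vertex. Cones and children below refer to this region.

If $|S'|=1$, cut at the vertex of $S'$.

If $|S'|\ge2$, start at $x=a'$. Find the children of $x$ by querying $x$ against the next layer of $W'$, and query each child against $S'$. If the cone of some child contains more than half of $S'$, move to that child and repeat. Otherwise stop.

The cone of the final vertex $x$ contains more than half of $S'$, hence at least two of its vertices. Since $S'$ lies in a single layer, $x\notin S'$. Every vertex other than $x$ in the cone of $x$ lies in the cone of a child of $x$. So some child $c$ satisfies
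$$\frac{|S'|}{2\Delta}\le|S'\cap W'[c]|\le\frac{|S'|}2.$$
Cut at $c$. Each of the two new regions contains at most $(1-\frac1{2\Delta})|S'|$ vertices of $S$.

The walk scans each layer of $W'$ at most once and examines at most $\Delta h$ children. Including the cut, it costs at most $2|W'|+\Delta h|S'|$ queries. The current regions are disjoint, so by (2) a round costs at most
$$2|W|+\Delta h|S|\le(2+3\Delta)|W|.$$
After $O(\Delta\log n)$ rounds, each region contains at most one vertex of $S$. After one more round, every vertex of $S$ is a root. This proves the claim.

**Conclusion.** Apply the height reduction to all regions of positive height, and repeat. After $O(\log n)$ repetitions, all heights are zero. Since the regions are disjoint, each repetition costs $O(\Delta^2|W|\log n)$ queries. ∎

## 4. From regions to a cover of small diameter

The following standard ball-growing lemma concerns a known graph and uses no queries.

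**Lemma 6.** Given any graph $H$ on $V$, we can compute in polynomial time a family of vertex sets such that

1. every edge of $H$ has both ends in some set;
2. every vertex lies in $O(\log n)$ sets;
3. any two vertices in a common set are at distance at most $4\log_2n$ in $H$.

*Proof.* We work in passes. Let $F$ be the set of edges not yet covered. A pass starts with the graph $(V,F)$ and repeats the following until no vertex remains.

Pick a remaining vertex. Let $e(r)$ be the number of remaining edges with both ends in its radius-$r$ ball in the remaining graph. Let $f(r)$ be the number with at least one end in that ball. Take the least $r\ge0$ with $f(r)\le2e(r)$. Output this ball and delete its vertices.

For $i<r$ we have $e(i+1)\ge f(i)\ge2e(i)+1$. Hence $e(r)\ge2^r-1$, and so $r\le2\log_2n$.

The sets output in one pass are disjoint. At least half of the edges removed with each ball lie inside it, so a pass covers at least half of $F$. Thus $O(\log n)$ passes suffice. ∎

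**Proposition 7.** Suppose we are given regions $(a_i,W_i)$ such that the sets $W_i$ form a cover, $|W_i|\le K$ for all $i$, and $\sum_i|W_i|\le M$. For any integer $L\ge1$, we can reconstruct $G$ deterministically with
$$\left(M+\frac{MK}{L^2}+nL\right)\Lambda^{O(1)}$$
queries.

*Proof.* Find a BFS tree of every region by Lemma 5. This costs $O(\Delta^2M\log^2n)$ queries.

In the tree on $W_i$, choose the residue class of depths modulo $L$ that contains the fewest vertices. Let $P_i$ consist of these vertices and the root, so that $|P_i|\le1+|W_i|/L$. For $v\in W_i$, let $\pi_i(v)$ be its nearest tree ancestor in $P_i$, possibly $v$ itself. The map $\pi_i$ is known without further queries, and $d(v,\pi_i(v))\le L-1$.

Query all pairs within each $P_i$. The number of these queries is at most
$$\sum_i\left(1+\frac{|W_i|}L\right)^2\le2M+\frac{2MK}{L^2}.$$

Define a graph $H$ on $V$ by joining distinct vertices $u,v$ whenever, for some $i$,
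$$u,v\in W_i\quad\text{and}\quad d(\pi_i(u),\pi_i(v))\le2L.$$
The graph $H$ is known, and it has two properties.

- *Every edge of $G$ is an edge of $H$.* An edge $uv$ lies in some $W_i$, and then $d(\pi_i(u),\pi_i(v))\le2(L-1)+1$.
- *Every edge $uv$ of $H$ satisfies $d(u,v)\le4L$.* This follows from the triangle inequality through $\pi_i(u)$ and $\pi_i(v)$.

Apply Lemma 6 to $H$. By the first property, the result is a cover of $G$ with overlap $O(\log n)$. By the second, it has diameter $O(L\log n)$ in $G$. Proposition 2 now reconstructs $G$ with $nL\Lambda^{O(1)}$ further queries. ∎

Note that Proposition 7 needs no bound on the overlap of the regions themselves.

**Proof of Theorem 1(a).** Use the single region $(a,V)$ for any vertex $a$. Then $M=K=n$, and Proposition 7 gives $(n+n^2/L^2+nL)\Lambda^{O(1)}$ queries. Take $L=\lceil n^{1/3}\rceil$. ∎

## 5. The randomized algorithm

Randomness is used only to obtain smaller regions at the start. The next lemma is essentially the Voronoi decomposition of [MZ1, KMZ], which is based on [TZ].

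**Lemma 8.** Let $1\le s\le n$ be an integer. With $O(ns\log^2n)$ queries in expectation, we can find $O(s\log^2n)$ regions that form a cover, each of size at most $5\kappa n/s$.

*Proof.* For a nonempty set $A\subseteq V$, write $d(v,A)=\min_{a\in A}d(v,a)$. For $a\in A$ and $w\in V$, define
$$W_a=\{v:d(a,v)\le d(v,A)+1\},\qquad C_A(w)=\{v:d(w,v)<d(v,A)\}.$$
We first record three facts that hold for every $A$.

*Each $(a,W_a)$ is a region.* If $z$ lies on a shortest path from $a$ to $v\in W_a$, then
$$d(a,z)=d(a,v)-d(z,v)\le d(v,A)+1-d(z,v)\le d(z,A)+1.$$

*The sets $W_a$ form a cover.* Let $uv$ be an edge with $d(u,A)\le d(v,A)$, and let $a\in A$ be nearest to $u$. Then $u\in W_a$, and $d(a,v)\le d(u,A)+1\le d(v,A)+1$.

*If $|C_A(w)|\le4n/s$ for all $w$, then $|W_a|\le5\kappa n/s$ for all $a$.* Let $v\in W_a\setminus B(a,1)$, and let $y$ be at distance two from $a$ on a shortest $a$–$v$ path. Then $d(y,v)=d(a,v)-2<d(v,A)$, so $v\in C_A(y)$. Thus $|W_a|\le\kappa+4\kappa n/s\le5\kappa n/s$.

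**Choosing $A$.** Let $\ell=\lceil8s\ln n\rceil$. Start with $A=\emptyset$ and $Z=V$. Perform the following round $\lfloor\log_2n\rfloor+1$ times, stopping early if $Z$ becomes empty.

1. Add $\ell$ independent uniform samples from $Z$ to $A$, and query them against $V$.
2. Draw independent uniform vertices $v_1,\dots,v_\ell$ from $V$, and query them against $V$.
3. Delete from $Z$ every $w$ for which at most $2\ell/s$ indices $i$ satisfy $v_i\in C_A(w)$.

This uses $O(ns\log^2n)$ queries and gives $|A|=O(s\log^2n)$.

Consider one round, conditioned on the past. There are two kinds of bad events.

- For some $v\in V$, step 1 misses the $\lceil|Z|/s\rceil$ members of $Z$ nearest to $v$, with ties broken in a fixed way. For each $v$, this has probability at most $e^{-\ell/s}\le n^{-8}$.
- Step 3 deletes some $w$ with $|C_A(w)|>4n/s$. The count for such a $w$ has mean greater than $4\ell/s$. By the Chernoff bound, $w$ is deleted with probability at most $e^{-\ell/(2s)}\le n^{-4}$.

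There are at most $n$ rounds. So with probability at least $1-2/n^2\ge1/2$, no bad event occurs. Assume this is the case.

After step 1 of a round, each vertex lies in $C_A(w)$ for at most $|Z|/s$ vertices $w\in Z$. The counts in step 3 therefore sum to at most $\ell|Z|/s$, and at most half of $Z$ survives. Hence $Z$ is empty at the end.

Every $w$ had $|C_A(w)|\le4n/s$ when it was deleted, and $C_A(w)$ only shrinks as $A$ grows. By the third fact, all sets $W_a$ have size at most $5\kappa n/s$.

The queries already made determine the sets $W_a$. We can therefore check the size bound and restart if it fails. The expected number of attempts is at most two. ∎

**Proof of Theorem 1(b).** Lemma 8 gives regions with $K=5\kappa n/s$ and $M=O(\kappa n\log^2n)$. Together with Proposition 7, the expected number of queries is
$$\left(ns+\frac{n^2}{sL^2}+nL\right)\Lambda^{O(1)}.$$
Take $s=L=\lceil n^{1/4}\rceil$. The output is always correct, because the regions always form a cover. ∎

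**Running time.** Every procedure above performs polynomially many operations on explicitly stored sets and graphs, in expectation for Lemma 8. The weights in Lemma 4 are powers of $1+\frac1{2\kappa}$ with exponent at most $b$, so they are rationals of polynomial bit length. This completes the proof of Theorem 1.
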